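# The sharp spectral bound for the torsion function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension $d\ge2$, the best constant $M_d$ in the inequality $\lambda(D)\|u_D\|_\infty\le M_d$ between the bottom of the Dirichlet spectrum and the torsion function of an open set $D\subset\mathbb R^d$. The same constant is optimal for Schrödinger operators with nonnegative potentials. No set of finite measure attains it, as conjectured by Henrot, Lucardesi and Philippin. In high dimension, $M_d=d/8+\sqrt{\pi d}/4+O(d^{1/6})$. For the isotropic $\alpha$-stable process, we show that the best constant over all open sets is asymptotic to $(d/8)^{\alpha/2}/\Gamma(1+\alpha/2)$, answering a question of Panzo.

## 1. Introduction

Throughout, $d\ge2$. Let $D\subset\mathbb R^d$ be open and nonempty, and let $V\ge0$ be a locally bounded Borel function on $D$. Let $\lambda(D,V)$ be the bottom of the spectrum of $-\Delta+V$ with Dirichlet conditions. Let $G_{D,V}$ be its Green function, extended by zero. The *torsion function*, or landscape function, is
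$$u_{D,V}(x)=\int G_{D,V}(x,y)\,dy .$$
We omit $V$ when it is zero. Then $u_D$ is the mean exit time of Brownian motion with generator $\Delta$. The problem is to find
$$M_d=\sup\{\lambda(D)\|u_D\|_\infty:\ \lambda(D)>0\}.$$

### Previous results

The corresponding infimum is $1$ [2, 12]. Van den Berg and Carroll [3] proved $M_d\le 4+3d\log2$. Vogt [17] improved this to
$$M_d\le \frac d8+c\sqrt d+1,\qquad c=\tfrac14\sqrt{5(1+\tfrac14\log2)}\approx0.606,$$
and noted that balls give $d/8+O(d^{1/3})$. Bañuelos, Mariano and Wang [1] refined his estimate, obtaining $M_2\le2.038$, and described the sharp bound as wide open.

In the plane, the disc gives $1.446$ and the equilateral triangle gives $1.462$. Henrot, Lucardesi and Philippin [12] showed that the triangle is not a maximizer. They conjectured that no bounded open set is a maximizer, and excluded $C^2$ sets at which the functional is shape differentiable.

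For isotropic $\alpha$-stable processes, Giorgi and Smits [11] obtained upper bounds that grow superexponentially in $d$. Panzo [16] proved a bound for *convex* domains that is asymptotic to $2(d/8)^{\alpha/2}/\Gamma(1+\alpha/2)$. He asked for a direct method and for an asymptotically sharp bound. The recent survival estimates of [15] hold in all open sets, but with unspecified constants.

### New results

Let $j$ be the first positive zero of the Bessel function $J_{d/2-1}$, and put
$$k(r)=\frac{d-1}{r},\qquad p(r)=\frac{J_{d/2}(r)}{J_{d/2-1}(r)}.$$
We show in Section 2 that there is a unique $w:(0,\infty)\to(0,1)$ satisfying
$$w'=\frac{1-w^2}{1+3w^2}\,(3w^2-1-kw),\qquad w(\infty)=\frac1{\sqrt3},\tag{1}$$
and a unique $R\in(0,j)$ satisfying
$$p(R)=w(R)+\frac{2R}{d}\bigl(1-w(R)^2\bigr).\tag{2}$$
Define
$$M=\frac{R^2}{2d}+\frac1{2\,(1-w(R)^2)}.\tag{3}$$

**Theorem 1.**

(a) If $\lambda(D,V)>0$, then $\lambda(D,V)\|u_{D,V}\|_\infty\le M$.

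(b) $M_d=M$. The supremum is approached by smooth, bounded, connected domains.

(c) The inequality in (a) is strict whenever $|D|<\infty$. The supremum of $\lambda(D)\|u_D\|_\infty$ over convex domains is strictly less than $M_d$.

Numerical integration of (1) gives $M_2\approx1.661$ and $M_3\approx1.916$. These decimal values are not certified and are not used in the proofs.

**Theorem 2.** As $d\to\infty$,
$$M_d=\frac d8+\frac{\sqrt{\pi d}}4+O(d^{1/6}).$$

Thus a term of order $\sqrt d$, which is absent for balls, is necessary.

For $0<\alpha<2$, define $M_{d,\alpha}$ in the same way as $M_d$, using the process with generator $-(-\Delta)^{\alpha/2}$ killed on leaving $D$. The supremum is again over all open sets. Put
$$\Lambda(z)=2^\alpha\frac{\Gamma(\frac{z+\alpha}2)\Gamma(\frac{d-z}2)}{\Gamma(\frac z2)\Gamma(\frac{d-z-\alpha}2)},\qquad
N=\Lambda\Bigl(\frac{d-\alpha}2\Bigr)-\Lambda\Bigl(-\frac{3\alpha}4\Bigr),\qquad
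\gamma=\frac{\Gamma(\frac{d-\alpha}2)}{2^\alpha\Gamma(1+\frac\alpha2)\Gamma(\frac d2)}.$$

**Theorem 3.** For all $d\ge2$ and $0<\alpha<2$, we have $M_{d,\alpha}\le2.12\,\gamma N$. For fixed $\alpha$, as $d\to\infty$,
$$M_{d,\alpha}\sim\gamma N\sim\frac{(d/8)^{\alpha/2}}{\Gamma(1+\alpha/2)}.$$

We do not determine the best constant for convex domains, or $M_{d,\alpha}$ in a fixed dimension.

### Method

Let $G$ be the Green function with pole $0$. A lower bound on $\lambda$ implies Hardy inequalities that are *linear* in $G^2$. Subharmonicity of $G$ is a *convex* condition on $G^2$, and $u(0)=\int G$ is *concave* in $G^2$. One can therefore hope to certify a global optimum by Lagrange multipliers, and we construct these explicitly.

The optimum is a radial killing measure. It vanishes in $B_R$, charges the sphere $\partial B_R$, and has a positive density outside.

The Hardy inequalities come from the classical ground-state, or Agmon, identity; see [9] for a nonlocal version. To pass from measures to domains we use homogenization [4, 5, 6]. Perforated domains were used for the opposite bound in [2, 12]. For an analogous sharp constant without extremal domains, in the hot spots problem, see [7].

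## 2. The differential equation

Put $P=(1-w^2)^{-1}$ and $m(r)=r^2/(2d)+P(r)/2$, so that $M=m(R)$.

**Lemma 4.** Problem (1) has a unique solution. It is nonincreasing, and $P$ is convex.

*Proof.* The substitution $\xi=\log\bigl(w/(1-w^2)^2\bigr)$ maps $(0,1)$ increasingly onto $\mathbb R$. It turns (1) into
$$\xi'=A-k,\qquad A=3w-1/w .$$
We have
$$\frac{dA}{d\xi}=\frac{1-w^2}{w},\qquad \frac{dP}{d\xi}=\frac{2w^2}{(1-w^2)(1+3w^2)}.\tag{4}$$
As functions of $\xi$, therefore, $A$ is increasing and concave, while $P$ is increasing and convex.

The absolute difference of two solutions $\xi$ is nondecreasing in $r$. This gives uniqueness.

For existence, let $\xi_*$ be the zero of $A$, and solve backwards from $\xi_n(n)=\xi_*$, where $n>d$. We have $\xi_n'(n)<0$, and $\xi_n''=k/r>0$ at any zero of $\xi_n'$. Hence $\xi_n'<0$ to the left of $n$. It follows that $0\le A(\xi_n)\le k$ and $|\xi_n'|\le k$, so $\xi_n$ exists on $(0,n]$. The values $\xi_n(d)$ are bounded, since $k(d)<1$ and $\sup A=2$. A subsequence therefore converges locally uniformly to a solution with $0\le A\le k$. This solution satisfies $\xi'\le0$ and $\xi(\infty)=\xi_*$.

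At any zero of $\xi''$,
$$\xi'''=A_{\xi\xi}\,(\xi')^2-2k/r^2<0 .$$
So if $\xi''$ were negative somewhere, it would remain negative. As $\xi'\le0$, this would force $\xi\to-\infty$. Thus $\xi$ is convex in $r$, and so is $P$. ∎

In particular, $m'$ is strictly increasing. Introduce
$$\sigma=-\frac{P'}P\ge0,\qquad q=2w+\sigma,\qquad b=\frac{2r}{dP},\qquad \beta=b-\sigma=\frac{2m'}P .$$
Since $\sigma=-2ww'/(1-w^2)$, equation (1) gives
$$w'=2wq-kw-1-w^2,\qquad (wP)'=wP(q-k)-1.\tag{5}$$

Let $\varphi(r)=r^{1-d/2}J_{d/2-1}(r)$. As a radial function it satisfies $-\Delta\varphi=\varphi$, and $p=-\varphi'/\varphi$. We use the standard identities
$$p'=1+p^2-kp,\qquad p(r)=\sum_{i\ge1}\frac{2r}{j_i^2-r^2},\tag{6}$$
where $j=j_1<j_2<\cdots$ are the positive zeros of $J_{d/2-1}$.

**Lemma 5.** The function $\Theta=p-w-b$ has exactly one zero $R$ in $(0,j)$. Moreover, $R>d/2$, $\Theta>0$ on $(R,j)$, and $\beta>0$ on $[R,\infty)$.

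*Proof.* By (6), $(r^{d-1}p)'=r^{d-1}(1+p^2)$. So $p\le2r/d$ for as long as $p\le1$. Since $p(j-)=\infty$, it follows that $j>d/2$ and that $p\le 2r/d$ on $(0,d/2]$. On that interval,
$$\Theta\le-w\,(1-2rw/d)<0 .$$
Also $\Theta(j-)=\infty$.

We have $b'=b/r+b\sigma$ and $b/r=2(1-w^2)-kb$. Together with (5) and (6), these give
$$\Theta'=p^2-w^2-k\Theta-(2w+b)\sigma=(p+w+b-k)\Theta+(2w+b)\beta .$$
Multiply $\Theta$ by a positive integrating factor. The derivative of the product has the sign of $m'$. The product therefore first decreases, possibly on an empty interval, and then strictly increases. It is negative near $0$ and positive near $j$. So it has exactly one zero $R$, and $m'(R)>0$. The remaining claims follow. ∎

On $(0,j)$, put
$$s=p+w,\qquad B=\frac rd+wP,\qquad K=\frac{r^2}{2d}+\frac Bs .$$

**Lemma 6.** $M=K(R)>j^2/(2d)$.

*Proof.* The definitions give $2B=P(s-\Theta)$ and $s-q=\Theta+\beta$. In particular, $K(R)=M$. By (5) and (6),
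$$B'=wPq-kB,\qquad s'=s^2-ks-2w(s-q).$$
Consequently,
$$K'=\frac{w(s-q)(2B-Ps)}{s^2}=-\frac{wP\,(\Theta+\beta)\,\Theta}{s^2}.$$
This is negative on $(R,j)$, and $K(j-)=j^2/(2d)$. ∎

## 3. The extremal operator

We identify radial functions with their profiles, writing $r=|x|$. Define a positive, continuous, decreasing function $h$ by
$$h(r)=\frac{R^{1-d}}{s(R)}+\int_r^R t^{1-d}\,dt\quad(r\le R),\qquad h'=-qh\quad(r>R).$$
Put $G_*=h/|S^{d-1}|$ and
$$u_*=\begin{cases}M-r^2/(2d),&r\le R,\\ P/2,&r\ge R,\end{cases}\qquad
\phi=\begin{cases}C\varphi,&r\le R,\\ \sqrt{PG_*},&r\ge R,\end{cases}$$
where $C>0$ makes $\phi$ continuous. Finally, let
$$\mu=\beta(R)\,\mathcal H^{d-1}|_{\partial B_R}+V_*\mathbf 1_{\{r>R\}}\,dx,\qquad V_*=q^2-kq-q'.$$

**Lemma 7.** The measure $\mu$ is nonnegative. In the sense of distributions,
$$(-\Delta+\mu)G_*=\delta_0,\qquad(-\Delta+\mu)\phi=\phi,\qquad(-\Delta+\mu)u_*=1 .$$
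Moreover, $\int G_*=M$.

*Proof.* The equations are clear in $B_R$. Write $(g_0,g_1,g_2)=(G_*,\phi,u_*)$. For $r>R$ we have $-g_i'/g_i=q-iw$, so (5) gives
$$\frac{\Delta g_i}{g_i}=V_*-i(1+w^2)+i^2w^2 .$$
For $i=0,1,2$, this equals $V_*$, $V_*-1$ and $V_*-1/u_*$, as required.

By (2), the left limit of $-g_i'/g_i$ at $R$ is $s-iw$. Thus $g_i'/g_i$ jumps by $s(R)-q(R)=\beta(R)$. This proves the equations across the sphere.

Lemma 5 gives $\beta(R)>0$. For $r>R$, Lemmas 4 and 5 give
$$V_*u_*=1+\Delta u_*=m''+km'>0.$$

Finally, $h$ decays exponentially because $q\ge2/\sqrt3$. By (5), $(r^{d-1}hwP)'=-r^{d-1}h$ for $r>R$. Integrating by parts on $(0,R)$, we obtain
$$\int_0^\infty r^{d-1}h\,dr=\frac{R^2}{2d}+R^{d-1}h(R)\Bigl(\frac Rd+w(R)P(R)\Bigr)=K(R)=M.\qquad∎$$

The two multipliers are
$$f=\frac{\phi}{G_*},\qquad \psi=u_*-\frac{\phi^2}{2G_*}.$$

**Lemma 8.** We have $\psi\ge0$, $\psi(0+)=M$, $\psi=0$ for $r\ge R$, and $\psi'(R-)=0$. For $r\ne0,R$,
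$$1=-\Delta\psi+G_*\bigl(f^2-|\nabla f|^2\bigr).\tag{7}$$

*Proof.* For $r>R$ we have $\psi=0$, $G_*f^2=P$ and $f'/f=w$. This gives (7) there.

At $R$, the functions $u_*$ and $\phi^2/(2G_*)$ have the same value and the same left logarithmic derivative, namely $2w-s$. Hence $\psi'(R-)=0$. Also $\psi(0+)=M$, because $G_*(0+)=\infty$.

For every positive smooth $g$, we have in $B_R\setminus\{0\}$
$$\Delta\frac{\phi^2}{g}=\frac{\phi^2}{g}\Bigl(-2-\frac{\Delta g}{g}+2\Bigl|\nabla\log\frac\phi g\Bigr|^2\Bigr).\tag{8}$$
Taking $g=G_*$ proves (7) for $r<R$.

For positivity, take $g=u_*$ in (8). This gives
$$\Delta\frac{\phi^2}{u_*}=\frac{2\phi^2}{u_*}\Bigl(\frac1{2u_*}+v^2-1\Bigr),\qquad v=p-\frac{2r}{2dM-r^2}.$$
By (6),
$$v=\frac{2r\,(2dM-j^2)}{(j^2-r^2)(2dM-r^2)}+\sum_{i\ge2}\frac{2r}{j_i^2-r^2}.$$
Lemma 6 shows that $v$ is positive and increasing on $(0,R]$. So $1/(2u_*)+v^2$ is increasing there. Its value at $R$ is $1/P+w^2=1$.

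It follows that $\phi^2/u_*$ is superharmonic in $B_R$. Therefore
$$Y=G_*-\frac{\phi^2}{2u_*}=\frac{G_*}{u_*}\,\psi$$
is subharmonic for $0<r<R$. Since $Y(R)=Y'(R-)=0$ and $r^{d-1}Y'$ is nondecreasing, we get $Y'\le0$ and $Y\ge0$. Hence $\psi\ge0$. ∎

## 4. Proof of Theorem 1

The upper bound follows from a stronger inequality for the Green function.

**Proposition 9.** Suppose that $0\in D$ and $\lambda(D,V)\ge1$. Then $G=G_{D,V}(0,\cdot)$ satisfies
$$\int_{\mathbb R^d}\frac{G^2}{G_*}\le M .$$

*Proof.* Exhaust the component of $D$ containing $0$ by smooth, relatively compact domains. Their eigenvalues are at least $1$, and their Green functions increase to $G$. We may therefore assume that $D$ is smooth and bounded and that $V$ is bounded.

Then $G$ is locally Lipschitz and subharmonic on $\mathbb R^d\setminus\{0\}$. We have $G\le G_D(0,\cdot)$. Near $0$, both $G_D(0,\cdot)$ and $G_*$ differ from the fundamental solution by a bounded function. Hence
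$$\limsup_{x\to0}G(x)/G_*(x)\le1.\tag{9}$$

*Step 1: the spectral constraint.* Let $\eta$ be Lipschitz on $\overline D$ and vanish near $0$. Testing the equation for $G$ with $\eta^2G$ gives
$$\int\eta^2G^2\le\int\bigl(|\nabla(\eta G)|^2+V\eta^2G^2\bigr)=\int G^2|\nabla\eta|^2 .$$
Since $f(0+)=0$, we may take $\eta=(f-\varepsilon)_+$ and let $\varepsilon\to0$. This yields
$$\int G^2\bigl(f^2-|\nabla f|^2\bigr)\le0.\tag{10}$$
Both terms are finite. This follows from (9), the bound $G_*|f'|\le|\phi'|+\phi|h'|/h$, and
$$\int_0^R(h'/h)^2r^{d-1}\,dr=\int_0^R\frac{-h'}{h^2}\,dr=\frac1{h(R)} .$$

*Step 2: subharmonicity.* The function
$$Z=\frac{G^2}{G_*}=\sup_{c\ge0}\,(2cG-c^2G_*)$$
is subharmonic in $B_R\setminus\{0\}$, because it is continuous and $G_*$ is harmonic there. Thus
$$z(r)=\int_{S^{d-1}}Z(r\omega)\,d\omega$$
is a convex function of $h(r)$ for $0<r\le R$.

By (9), $\limsup z/h\le1$ as $h\to\infty$. The slope $F=dz/dh=-r^{d-1}z'$ is therefore at most $1$, and it is nonincreasing in $r$. Integrating by parts twice and using Lemma 8,
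$$\int_{B_R\setminus B_\varepsilon}Z\,(-\Delta\psi)
=\varepsilon^{d-1}z(\varepsilon)\psi'(\varepsilon)+F(\varepsilon+)\psi(\varepsilon)+\int_{(\varepsilon,R)}\psi\,dF .$$
The last term is nonpositive, and the middle term is at most $\psi(\varepsilon)$. The first term tends to zero, because $z=O(h)$ and the formula for $\psi$ gives
$$r^{d-1}h\,\psi'=O\bigl(r^dh+r^{d-1}+1/h\bigr)\qquad(r\to0).$$
By (7) and Step 1, $Z\Delta\psi$ is integrable. Hence
$$\int_{B_R}Z\,(-\Delta\psi)\le M.\tag{11}$$

Multiply (7) by $Z$, integrate, and apply (10) and (11). ∎

### Parts (a) and (c)

Scale so that $\lambda(D,V)=1$. For $x\in D$, Proposition 9 and the Cauchy–Schwarz inequality give
$$u_{D,V}(x)^2\le M\int_{D-x}G_*\le M^2.\tag{12}$$
This proves (a).

The function $G_*$ is positive and radially decreasing. If $|D|<\infty$, the integral in (12) is at most the integral of $G_*$ over the centred ball of volume $|D|$. That number is less than $M$ and does not depend on $x$.

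If $D$ is convex and $\lambda(D)=1$, then $D$ contains no ball of radius greater than $j$. So $D-x$ misses a half-space at distance at most $j$ from $0$. The integral in (12) is then at most $M-\int_{\{y_1>j\}}G_*$, uniformly in $D$ and $x$. This proves (c).

### Part (b)

We use the following case of the density theorem of Dal Maso and Mosco [6]; see [5] for an explicit construction.

> Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a ball, and let $\nu$ be a finite nonnegative measure on $\Omega$ that vanishes on sets of zero capacity. There are open sets $D_n\subset\Omega$ with the following property. For each $g\in L^2(\Omega)$, the solutions $T_ng\in H^1_0(D_n)$ of $-\Delta v=g$, extended by zero, converge in $L^2(\Omega)$ to the solution $Tg\in H_0^1(\Omega)\cap L^2(\nu)$ of $(-\Delta+\nu)v=g$.

Fix $0<\varepsilon<1$ and choose $L>R$ with $\varepsilon L^2>2dM$. Apply the theorem with $\Omega=B_L$ and $\nu=\mu|_{B_L}$.

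For $v\in C_c^\infty(B_L)$, testing the equation for $\phi$ with $v^2/\phi$ gives
$$\int|\nabla v|^2+\int v^2\,d\mu-\int v^2=\int\phi^2|\nabla(v/\phi)|^2\ge0 .$$
Thus $\|T\|_{2\to2}\le1$.

It follows that $\liminf\lambda(D_n)\ge1$. Otherwise, $\lambda(D_n)\to\ell<1$ along a subsequence. By Rellich's theorem, we may assume that normalized ground states converge in $L^2$ to a unit vector $e$. Then $e=\ell Te$, a contradiction.

The function
$$\underline u=(1-\varepsilon)u_*-\varepsilon|x|^2/(2d)$$
satisfies $(-\Delta+\mu)\underline u\le1$ and is negative on $\partial B_L$. The weak maximum principle gives $T1\ge\underline u$. Therefore
$$\liminf\|u_{D_n}\|_\infty\ge\|T1\|_\infty\ge(1-\varepsilon)M .$$
Letting $\varepsilon\to0$ gives $M_d\ge M$. The exhaustion used in Proposition 9 shows that smooth, bounded, connected domains suffice. ∎

**Remark (stability).** Since $\int G_*=M$, Proposition 9 is equivalent to
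$$\int\frac{(G-G_*)^2}{G_*}\le2\bigl(M-u_{D,V}(0)\bigr).$$
So, after scaling and translation, the Green functions of every maximizing sequence converge to $G_*$ in $L^1$.

## 5. Proof of Theorem 2

Put $n=(d-1)/2$ and consider $r\ge n$, so that $k\le2$. By (4),
$$\frac{dP}{d\xi}=\frac P2-\frac1{2(1+3w^2)} .$$
Also $2-A=(1-w)(1+3w)/w$. Writing $\xi'=(2-k)-(2-A)$, we find
$$P'=\Bigl(1-\frac nr\Bigr)P-1-E,\qquad
E=\frac{2-k}{2(1+3w^2)}+\frac{(1-w)(3w^2-1)}{(1+w)(1+3w^2)} .$$
Since $1/\sqrt3\le w<1$ and $2-A=2-k+|\xi'|$,
$$0\le E\le\tfrac14(2-k)+\tfrac18(2-A)\le(2-k)+|\xi'| .$$

Let $\omega(r)=r^ne^{-r}$ and
$$I(r)=\frac1{\omega(r)}\int_r^\infty\omega=\int_0^\infty(1+t/r)^ne^{-t}\,dt .$$
Integrating $(\omega P)'=-\omega(1+E)$ gives $P-I=\omega^{-1}\int_r^\infty\omega E\ge0$.

Now $(2-k)\omega=-2\omega'$, and $|\xi'|$ is nonincreasing because $\xi$ is convex and nonincreasing. Hence
$$0\le P-I\le2+|\xi'|I\le2+(2-A)P=2+\frac{1+3w}{w(1+w)}\le5.\tag{13}$$

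Laplace's method gives
$$I(n)=n\int_0^\infty e^{-n(t-\log(1+t))}\,dt=\sqrt{\pi n/2}+O(1)=\tfrac12\sqrt{\pi d}+O(1).$$
The function $I$ is decreasing and satisfies $I'+1=(1-n/r)I$. Thus $0\le I'+1\le(r-n)I(n)/n$.

By Lemma 5 and the classical estimate $j=d/2+O(d^{1/3})$, the number $x=R-n$ is positive and $O(d^{1/3})$. Therefore
$$I(R)=\tfrac12\sqrt{\pi d}-x+O(d^{1/6}),\qquad \frac{R^2}{2d}=\frac d8+\frac x2+O(1).$$
Insert these and (13) into $M=R^2/(2d)+P(R)/2$. The terms in $x$ cancel, which proves Theorem 2. ∎

## 6. Proof of Theorem 3

We again estimate the square of the Green function. Notation in this section is independent of Sections 2–5.

Let $\mathcal L=(-\Delta)^{\alpha/2}$, with jump kernel $J$ and form
$$\mathcal E(v,v)=\tfrac12\iint J(x-y)(v(x)-v(y))^2\,dx\,dy .$$
Put $a=(d-\alpha)/2$ and $\kappa=3\alpha/4$. We use two standard facts; see [14].

First, the free Green function $G_0$ is a multiple of $|x|^{\alpha-d}$, and $\int_{B_1}G_0=\gamma$.

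Second, for $x\ne0$,
$$\mathcal L|x|^{-z}=\Lambda(z)|x|^{-z-\alpha}\qquad(-\alpha<\operatorname{Re}z<d).\tag{14}$$
For $0<z<d-\alpha$ this is the Riesz composition formula, and both sides are analytic in $z$.

Note that $\Lambda(2a-z)=\Lambda(z)$. For fixed $z$ with $\operatorname{Re}z>-\alpha$, Stirling's formula gives
$$\Lambda(a+z)\sim(d/2)^\alpha,\qquad\Lambda(z)=O(d^{\alpha/2})\qquad(d\to\infty).\tag{15}$$
Hence $N\sim(d/2)^\alpha$ and $\gamma N\sim(d/8)^{\alpha/2}/\Gamma(1+\alpha/2)$.

### Lower bound

Herbst's Hardy inequality [13] states that $\mathcal E(v,v)\ge\Lambda(a)\int v^2|x|^{-\alpha}$. So the unit ball has eigenvalue at least $\Lambda(a)$. By Getoor's formula [10], the mean exit time from its centre is
$$\frac{\Gamma(d/2)}{2^\alpha\Gamma(1+\alpha/2)\Gamma((d+\alpha)/2)}\sim\gamma .$$
Thus $M_{d,\alpha}\ge(1-o(1))\gamma N$.

### A weighted inequality

By exhaustion, translation and scaling, it suffices to bound $\int G$ when $D$ is bounded, contains $0$, and has eigenvalue $N$. Here $G\le G_0$ is the stable Green function of $D$ with pole $0$.

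Let $\chi(t)=\sum_l c_lt^{i\tau_l}$ be a real-valued finite sum with $\tau_l\in\mathbb R$, independent of $d$. Set
$$f(x)=|x|^{a+\kappa}\chi(|x|^\alpha),\qquad\rho(x)=|x|^{-2a-\kappa},$$
$$W(x)=\frac1{2\rho(x)}\int J(x-y)\rho(y)(f(x)-f(y))^2\,dy .$$
Expanding the square gives
$$2\rho W=2f\,\mathcal L(\rho f)-\mathcal L(\rho f^2)-f^2\mathcal L\rho .$$
The functions $\rho f=|x|^{-a}\chi$, $\rho f^2=|x|^\kappa\chi^2$ and $\rho$ are finite sums of powers covered by (14). By (15) and the symmetry of $\Lambda$, only the first term contributes to leading order in $d$. We obtain
$$0\le W(x)\le N|x|^{2a+2\kappa-\alpha}\bigl(\chi(|x|^\alpha)^2+\delta_d(\chi)\bigr),\tag{16}$$
with constants $\delta_d(\chi)\ge0$ that tend to $0$ as $d\to\infty$. For $\chi=1$ the same calculation gives equality with $\delta_d(1)=0$.

We claim that
$$N\int f^2G^2\le\int WG^2.\tag{17}$$
For small $\varepsilon$, let $g=\mathbf 1_{B_\varepsilon}/|B_\varepsilon|$, and let $v$ be its Green potential in $D$. Then $v$ belongs to the form domain of $D$. It satisfies $0\le v\le C\max(|x|,\varepsilon)^{\alpha-d}$, and $v\to G$ almost everywhere as $\varepsilon\to0$.

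Since $a+\kappa>1$, the function $f$ is locally Lipschitz. So $fv$ and $f^2v$ also belong to the form domain. The ground-state identity gives
$$N\int f^2v^2\le\mathcal E(fv,fv)=\int gf^2v+\tfrac12\iint J(x-y)\,v(x)v(y)\,(f(x)-f(y))^2\,dx\,dy .$$
The first term on the right is $O(\varepsilon^{2\kappa})$. The second is at most $\int Wv^2$, because
$$2v(x)v(y)\le v(x)^2\frac{\rho(y)}{\rho(x)}+v(y)^2\frac{\rho(x)}{\rho(y)} .$$
Since $Wv^2\le C|x|^{2\kappa-d}\mathbf 1_D$, dominated convergence proves (17).

Let $\theta(t)\in[0,1]$ be the root mean square of $G/G_0$ over the sphere $|x|^\alpha=t$. Polar coordinates give
$$\int G\le\gamma\int_0^\infty\theta\,dt.\tag{18}$$
In the same coordinates, (16) and (17) become
$$\int_0^\infty\theta^2\chi^2\,t^{1/2}(t-1)\,dt\le\delta_d(\chi)\int_0^\infty\theta^2\,t^{1/2}\,dt.\tag{19}$$

### The explicit bound

Take $\chi=1$ in (19). Since $\theta\le1$,
$$\int_1^\infty\theta^2t^{1/2}(t-1)\,dt\le\int_0^1t^{1/2}(1-t)\,dt=\frac4{15}.\tag{20}$$
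For $T>1$, put
$$\ell(T)=\int_T^\infty\frac{dt}{t^{1/2}(t-1)}=\log\frac{\sqrt T+1}{\sqrt T-1}.$$
The Cauchy–Schwarz inequality gives
$$\int_0^\infty\theta\,dt\le T+\sqrt{4\ell(T)/15}.$$
At $T=1.21$ we have $\ell(T)=\log21$, and the right side is less than $2.12$. By (18), $M_{d,\alpha}\le2.12\,\gamma N$.

### The sharp asymptotic bound

Splitting at $t=2$ and using (20) shows that $\int_0^\infty\theta^2t^{1/2}\,dt\le3$.

Fix $0<\varepsilon<1/2$. Choose $\chi$ so that
$$\chi\ge1\ \text{ on }[1,1/\varepsilon],\qquad\int_0^1\chi^2\,dt\le\varepsilon .$$
To construct it, take a continuous periodic function of $\log t$ with values in $[0,2]$ and a long period. Let it equal $2$ on $[0,\log(1/\varepsilon)]$ and vanish, modulo the period, outside a small neighbourhood of that interval. Then approximate it uniformly by a real trigonometric polynomial.

By (19),
$$\int_1^{1/\varepsilon}\theta^2t^{1/2}(t-1)\,dt\le\varepsilon+3\delta_d(\chi).$$
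Split $\int\theta$ at $1+\varepsilon$ and $1/\varepsilon$. The Cauchy–Schwarz inequality and (20) give
$$\int_0^\infty\theta\,dt\le1+\varepsilon+\sqrt{(\varepsilon+3\delta_d(\chi))\,\ell(1+\varepsilon)}+\sqrt{4\ell(1/\varepsilon)/15}.$$
The right side does not depend on $D$. It tends to $1$ when we let $d\to\infty$ and then $\varepsilon\to0$. By (18), $M_{d,\alpha}\le(1+o(1))\gamma N$. ∎
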